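# Random superpatterns: the threshold lies strictly between k²/4 and k²/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** A permutation is a *k-superpattern* if it contains every permutation of length $k$ as a pattern. Alon conjectured in 1999 that a random permutation of length $(1/4+\varepsilon)k^2$ is a $k$-superpattern with high probability, for every $\varepsilon>0$. We show that the order of magnitude is right and the constant is wrong. Length $0.499k^2$ suffices, but for some $\varepsilon>0$ a specific layered pattern is typically missing at length $(1/4+\varepsilon)k^2$. The upper bound gives the shortest known superpatterns for large $k$, and it disproves the conjecture of Eriksson, Eriksson, Linusson and Wästlund that the minimum length is asymptotic to $k^2/2$.

## 1. Introduction

Let $\sigma_n$ be a uniformly random permutation of $[n]$. How large must $n$ be for $\sigma_n$ to have a subsequence of length $k$ with a prescribed shape?

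For an alternating subsequence, $n\sim 3k/2$ is enough (Stanley [S]). Cai [C] found the exact mean length of the longest alternating subsequence when a minimum jump is also imposed. For an increasing subsequence one needs $n\sim k^2/4$ (Logan and Shepp [LS], Vershik and Kerov [VK]). We treat the general form of the question, in which all shapes must appear at once.

A permutation *contains* $\pi\in S_k$ if it has a subsequence in the same relative order as $\pi$. It is a *$k$-superpattern* if it contains every $\pi\in S_k$. We write "whp" for "with probability tending to 1 as $k\to\infty$".

### Previous results

**Random superpatterns.** Alon conjectured (see [A, HK]) that $\sigma_n$ is whp a $k$-superpattern when $n=(1/4+\varepsilon)k^2$, for every fixed $\varepsilon>0$. He also posed the weaker problem of proving this for $n=1000k^2$. The best previous bound is $n=2000k^2\log\log k$, due to He and Kwan [HK]. It was also open whether each single pattern appears whp at length $(1/4+\varepsilon)k^2$ [HK, Conjecture 5.3]. Altschuler, Dubroff and Tikhomirov [ADT] give a recent account of these problems. They show that monotone patterns are not the hardest ones to embed *online*.

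**Shortest superpatterns.** Let $\operatorname{sp}(k)$ be the minimum length of a $k$-superpattern. Chroman, Kwan and Singhal [CKS] proved $\operatorname{sp}(k)\ge 1.000076\,k^2/e^2$ for large $k$. Miller [M] proved $\operatorname{sp}(k)\le (k^2+k)/2$, and Engen and Vatter [EV] improved this to $\lceil (k^2+1)/2\rceil$. Eriksson, Eriksson, Linusson and Wästlund [EELW] conjectured that $\operatorname{sp}(k)\sim k^2/2$.

### New results

**Theorem 1.** *If $n\ge 0.499k^2$, then $\sigma_n$ is whp a $k$-superpattern. In particular, $\operatorname{sp}(k)\le\lceil 0.499k^2\rceil$ for all large $k$.*

This solves Alon's $O(k^2)$ problem and disproves the conjecture of [EELW].

Let $\pi_{k,m}\in S_k$ be the layered permutation
$$m,\,m-1,\dots,1,\quad 2m,\,2m-1,\dots,m+1,\quad\dots,$$
whose last layer may be shorter than $m$.

**Theorem 2.** *There are an integer $m$ and constants $\varepsilon,c_0>0$ such that, for all large $k$ and all $n\le(1/4+\varepsilon)k^2$,*
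$$\mathbb P(\sigma_n\text{ contains }\pi_{k,m})\le e^{-c_0k}.$$

This disproves Alon's conjecture, even in its single-pattern form. If $n(k)$ is the least $n$ for which $\sigma_n$ is a $k$-superpattern with probability at least $1/2$, the two theorems give
$$\frac14<\liminf_{k\to\infty}\frac{n(k)}{k^2}\le\limsup_{k\to\infty}\frac{n(k)}{k^2}<\frac12 .$$
We do not prove that $n(k)/k^2$ converges, and our $\varepsilon$ is not explicit.

### Methods and notation

For Theorem 1 (Sections 2–4) we embed a pattern by a procedure whose possible failures are all *local*. There are far fewer local failure events than patterns. As a result, all the failures relevant to a given pattern can be avoided by slightly translating the embedding.

For Theorem 2 (Section 5, which can be read independently) we show that a long decreasing layer has too little freedom to make up for the negative mean of the Tracy–Widom law.

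Throughout, $\Pi$ is a Poisson process of intensity 1 in $\mathbb R^2$, and rectangles are axis-parallel. Given that a rectangle contains $n$ points of $\Pi$, their relative order is that of $\sigma_n$. So the probability that a rectangle contains a given family of patterns depends only on its area, and increases with it. The corresponding probability for $\sigma_n$ increases with $n$.

## 2. Avoiding local events by translation

He and Kwan [HK] also try several shifted embeddings. The point of the next lemma is to take the union bound over local events instead of over patterns. A *cell* is a unit square with integer corners. Put $M=\lceil k^{1/10}\rceil$ and $L=\lceil k^{2/3}\rceil$.

**Lemma 3.** *Let $\mathcal E$ be a family of at most $e^M$ events, viewed as sets of point configurations. Suppose each has probability at most $k^{-3}$ and is determined by the points in a fixed set of at most $M$ cells. Then whp the following holds. For every choice of at most $k$ events from $\mathcal E$, there is $z\in\{0,\dots,L-1\}^2$ such that $\Pi-z$ belongs to none of them.*

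*Proof.* Fix $E\in\mathcal E$, determined by a set $U$ of at most $M$ cells. Call $z$ *bad* for $E$ if $\Pi-z\in E$. A translate $U+z$ shares a cell with at most $M^2$ translates, counting itself. So among any $M^3$ bad vectors we can greedily find $M$ whose translates of $U$ share no cell.

By independence, the probability that such $M$ bad vectors exist is at most $(L^2k^{-3})^M\le k^{-M}$. Hence, with probability at least $1-(e/k)^M$, every $E\in\mathcal E$ has fewer than $M^3$ bad vectors. Finally, $kM^3<L^2$ for large $k$. ∎

## 3. Rules for choosing one point

Put
$$\gamma=0.70639,\qquad \alpha=0.432,\qquad G(x)=x+\alpha x^{-1/3}\quad(x\ge1).$$
Then $\gamma^2<0.499$ and $G$ is increasing. Set $a_0=0$, $a_1=1$, $a_2=\sqrt3$, and define $a_j$ for $j\ge3$ by
$$G(a_j)=\gamma(j+1).$$
To within $10^{-5}$,
$$a_3=2.50758,\quad a_4=3.24000,\quad a_5=3.96541,\quad a_6=4.68658,\quad a_7=5.40496 .$$
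We have $a_j\le G(a_j)\le\gamma(j+1)$ for $j\ge2$, and $a_{j+1}\ge a_j+\gamma$ for $j\ge3$.

The number $a_j^2$ will bound the expected horizontal distance needed to place $j$ entries in a strip of height 1.

Suppose we must choose a point of $\Pi$ in $(0,\infty)\times(0,1)$, and must later place $p$ entries below it and $q$ entries above it. Put
$$V(y)=\frac{a_p^2}{y}+\frac{a_q^2}{1-y}.$$
**Rule $(p,q)$** selects the point $(X,Y)$ that minimizes $x+\psi(y)$, where $\psi\ge 0$ is defined as follows.

* If $p=q=0$, then $\psi=0$.
* If $p=0<q$, then $\psi(y)=a_q^2\,y/(1-y)$. If $q=0<p$, then $\psi(y)=a_p^2(1-y)/y$.
* If $p,q\ge1$, then $\psi=0$ on $J=\{y:V(y)\le a_{p+q+1}^2\}$ and $\psi=\infty$ elsewhere.

Let $T=X+\psi(Y)$, and call $\{(x,y):x+\psi(y)\le T\}$ the *explored set*.

The third case is a threshold rule of the kind used in [ADT]. That paper shows that online rules cannot achieve a worst-case constant below $0.505$. The second case looks ahead, like Kingman's greedy construction of increasing subsequences [K]. It looks ahead only into a region that will never be needed again.

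**Lemma 4.** *Each rule is almost surely well defined, and:*

*(a) $\mathbb E[X+V(Y)]\le a_{p+q+1}^2$.*

*(b) All moments of $T$ are finite. The same holds for $1/Y$ if $p\ge1$, and for $1/(1-Y)$ if $q\ge1$.*

*(c) The explored set lies in $\{x\le T\}$. It misses $(X,\infty)\times(0,Y)$ if $p\ge1$, and it misses $(X,\infty)\times(Y,1)$ if $q\ge1$.*

*Proof.* Part (c) follows from the monotonicity of $\psi$ in the second case, and from $T=X$ in the other cases. If $p=q=0$, then $X$ is a standard exponential variable, which gives (a) and (b).

**One side empty.** By symmetry take $p=0<q$, and put $B=a_q$. Then $X+V(Y)=T+B^2$ and $1/(1-Y)\le1+T/B^2$. The set $\{x+\psi(y)\le t\}$ has area
$$\Lambda(t)=t-B^2\log(1+t/B^2),$$
so $\xi=\Lambda(T)$ is a standard exponential variable. The inequality $1+z+z^2/2\le e^z$ with $z=\sqrt{2\xi}/B$ gives $\Lambda(B\sqrt{2\xi}+\xi)\ge\xi$. Thus $T\le B\sqrt{2\xi}+\xi$. This proves (b), and gives
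$$\mathbb E[X+V(Y)]\le B^2+\sqrt{\pi/2}\,B+1\le B^2+1.254B+1 .$$
For $q=2$ this is less than $6.18<a_3^2$. For $q=3$ it is less than $10.44<a_4^2$. For $q\ge4$ we have $B>3.2$, so it is at most $(B+\gamma)^2\le a_{q+1}^2$. For $q=1$ we compute exactly: $\mathbb ET=\int_0^\infty(1+t)e^{-t}\,dt=2$, so $\mathbb E[X+V(Y)]=3=a_2^2$.

**Both sides nonempty.** Put $A=a_p$, $B=a_q$ and $S=a_{p+q+1}$. We will show that
$$\int_0^1(S^2-V(y))_+\,dy\ge1. \tag{1}$$
It follows that $J$ is a compact subinterval of $(0,1)$ of positive length. Then $X$ is exponential with mean $1/|J|$ and $Y$ is uniform on $J$. This gives (b), and $\mathbb E[X+V(Y)]=(1+\int_JV)/|J|\le S^2$ by (1).

For $z\ge(A+B)^2$, solving a quadratic shows that $\{V\le z\}$ has length
$$z^{-1}\sqrt{(z-(A+B)^2)(z-(A-B)^2)}.$$
Substitute $z=(A+B+t)^2$ and put $d=S-A-B$. When $d\ge0$, the left side of (1) equals $\int_0^d f(t)\,dt$, where
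$$f(t)=\frac{2\sqrt{t(2A+t)(2B+t)(2A+2B+t)}}{A+B+t}.$$
By symmetry there are three cases.

*Case 1: $p=q=1$.* Integrating only over $[1/5,4/5]$ shows that the left side of (1) is at least $0.6a_3^2-4\log2$. This exceeds 1, since $a_3^2>6.2879$ and $4\log 2<2.7726$.

*Case 2: $p,q\ge2$.* Since $(2A+t)(2B+t)\ge4AB(1+t/(A+B))^2$, we have $f(t)^2\ge32tAB/(A+B)$. So (1) holds if
$$d\ge\varphi:=(9/128)^{1/3}(A^{-1}+B^{-1})^{1/3}.$$
Let $u=(A/(A+B))^{1/3}$ and $v=(B/(A+B))^{1/3}$. Since $u^3+v^3=1$,
$$(1-u)(1-v)=\frac{u^3v^3}{(1+u+u^2)(1+v+v^2)}\le\frac{(uv)^2}{9}\le\frac{4^{-2/3}}9<0.0441 .$$
Also $0.9559\,\alpha>0.4129>(9/128)^{1/3}$. Therefore
$$\alpha\big(A^{-1/3}+B^{-1/3}-(A+B)^{-1/3}\big)=\alpha(u+v-uv)(A^{-1}+B^{-1})^{1/3}\ge\varphi .$$
It follows that $G(A+B+\varphi)\le G(A)+G(B)\le\gamma(p+q+2)=G(S)$. Hence $d\ge\varphi$.

*Case 3: $p=1$ and $q\ge2$.* Here $d\ge0.4$. From $(2B+t)(2B+2+t)\ge4B(B+1+t)$ we get
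$$f(t)\ge4\sqrt{Bt}\,\Big(1+\frac{B-1}{2+t}\Big)^{-1/2}.$$
Under the probability density proportional to $\sqrt t$ on $[0,d]$, the mean of $1/(2+t)$ is at most $0.45$. Indeed, this mean decreases with $d$. For $d=0.4$ we have $1/(2+t)\le\frac12-\frac t{4.8}$, and $t$ has mean $0.24$.

Jensen's inequality now gives
$$\int_0^df\ge\tfrac83\sqrt B\,d^{3/2}(0.55+0.45B)^{-1/2}.$$
So it suffices to check that
$$d^3\ge0.0633+0.0774/B. \tag{2}$$
For $q\le5$ this follows from the listed values of $a_j$:

| $q$ | $d$ exceeds | $d^3$ exceeds | right side of (2) is below |
|---|---|---|---|
| 2 | 0.507 | 0.130 | 0.1090 |
| 3 | 0.457 | 0.095 | 0.0942 |
| 4 | 0.446 | 0.088 | 0.0872 |
| 5 | 0.439 | 0.084 | 0.0829 |

For $q\ge6$ we have $B>4.6$ and $S\ge B+1.4$. By convexity of $x^{-4/3}$,
$$d=2\gamma-1+\alpha(B^{-1/3}-S^{-1/3})\ge0.41278+\rho,\qquad\text{where }\rho=0.2016\,(B+0.7)^{-4/3}.$$
Hence $d^3\ge0.0703+0.51\rho$, and (2) follows from
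$$0.007B+0.51B\rho\ge0.0774 .$$
The function $B\rho$ decreases for $B\ge2.1$. It exceeds $0.09$ at $B=8$ and exceeds $0.08$ at $B=12$. This proves the last inequality on $[4.6,8]$ and on $[8,12]$. For $B\ge12$ the first term alone suffices. ∎

## 4. Proof of Theorem 1

Fix an integer $b\ge2$ so large that
$$\beta:=\gamma^2(1+1/b)^2+2/b<0.499 .$$
Put $R=b^3$ and $\ell=\lfloor k^{1/(20(R+2))}\rfloor$. Implied constants may depend on $b$. All estimates are uniform in the pattern $\pi\in S_k$. *Entry $i$* of $\pi$ has position $i$ and value $\pi(i)$.

### 4.1 Pieces, groups and the order of placement

Split the positions, from left to right, into $r=\lceil k/\ell\rceil$ intervals $P_1,\dots,P_r$ of size at most $\ell$, called *pieces*. Split the values into intervals of size $b$, with fewer than $b$ values left over.

Colour the pieces with colours $1,\dots,R$. Call a value interval *spoiled* if it has entries in two distinct pieces of the same colour. Under a uniformly random colouring this has probability at most $b^2/R=1/b$. So we may fix a colouring for which at most $k/b$ entries lie in spoiled intervals.

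The *groups* are the unspoiled intervals, together with one singleton for each remaining entry. The group with values $u+1,\dots,u+j$ will be placed in the *band* of heights $(u,u+j)$.

We place entries in order of colour, and within a colour in order of position. Thus each piece is placed in one pass from left to right.

At the turn of entry $i$, consider the maximal run of consecutive unplaced values of its group that contains $\pi(i)$. Let $p_i$ and $q_i$ be the numbers of values in this run below and above $\pi(i)$. These numbers are deterministic.

The *gap* $I_i$ is the open interval between the heights of the nearest placed entries of the group below and above $\pi(i)$. If one of these entries does not exist, we use the corresponding end of the band. Put $h_i=|I_i|$.

We apply rule $(p_i,q_i)$ in the half-strip $(x_i^-,\infty)\times I_i$, by means of the area-preserving map
$$(x,y)\mapsto\big(h_i(x-x_i^-),\ (y-\inf I_i)/h_i\big).$$
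Here $x_i^-$ is the abscissa of the previous point of the piece. For the first entry of a piece, it is a fixed starting abscissa chosen below. If the rule returns $(X_i,Y_i,T_i)$, then the chosen point has abscissa $x_i^-+X_i/h_i$, and nothing beyond $x_i^-+T_i/h_i$ is explored.

### 4.2 The schedule

First consider the *independent model*, in which the triples $(X_i,Y_i,T_i)$ are independent and have the laws given by their rules.

The height $h_i$ is the height of the band times at most $b-1$ factors, coming from distinct earlier entries $i'$ of the same group. Each factor is either $Y_{i'}$ with $p_{i'}\ge1$, or $1-Y_{i'}$ with $q_{i'}\ge1$. So different groups are independent. By Lemma 4(b), each fixed moment of $T_i/h_i$ is $O(1)$, and the same holds for $X_i/h_i\le T_i/h_i$.

Suppose a run of $j$ unplaced values has a gap of height $h$. Then the conditional expectation of $\sum X_i/h_i$ over that run is at most $a_j^2/h$. This follows by induction on $j$ from Lemma 4(a), because the first entry to be placed splits the gap into gaps of heights $hY$ and $h(1-Y)$.

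Write $\mu_i=\mathbb E[X_i/h_i]$. A group of size $b$ contributes at most $a_b^2/b$ to $\sum\mu_i$, and a singleton contributes at most 1. Hence
$$\sum_i\mu_i\le\frac{a_b^2}{b^2}\,k+\frac kb+b .$$
Define integers $t_0=0$ and
$$t_j=t_{j-1}+\Big\lceil \frac \ell b+\sum_{i\in P_j}\mu_i\Big\rceil .$$
Then $t_j-t_{j-1}=O(\ell)$ and
$$t_r\le(\beta+o(1))k. \tag{3}$$

Piece $P_j$ starts at abscissa $t_{j-1}$, and its *window* is $(t_{j-1},t_j)$. It *overruns* if $x_i^-+T_i/h_i\ge t_j$ for some $i\in P_j$. In that case
$$\sum_{i\in P_j}\Big(\frac{X_i}{h_i}-\mu_i\Big)\ge\frac{\ell}{2b}\qquad\text{or}\qquad\max_{i\in P_j}\frac{T_i}{h_i}\ge\frac\ell{2b}.$$
Collect the terms of the sum by groups. It becomes a sum of at most $\ell$ independent centred variables with bounded moments, so its $2\nu$-th moment is $O(\ell^\nu)$ for each fixed integer $\nu\ge1$. By Markov's inequality, the two events have probabilities $O(\ell^{-\nu})$ and $O(\ell^{1-2\nu})$. Taking $\nu$ large gives, for large $k$,
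$$\mathbb P(P_j\text{ overruns})\le k^{-3}. \tag{4}$$

### 4.3 Running the procedure on Π

Let $\Pi_j$ agree with $\Pi$ on $(t_{j-1},t_j)\times\mathbb R$, and with its own independent auxiliary Poisson process on $[t_j,\infty)\times\mathbb R$. The processes $\Pi_j$ are independent. We place $P_j$ using $\Pi_j$.

This realizes the independent model. Given the point selected by a rule, the process outside the explored set is still Poisson (by the Mecke formula). So it suffices to check that each half-strip in which we search is disjoint from the sets explored earlier in the same piece.

Consider an entry that comes after $i$ in the same piece. Its half-strip lies to the right of the point chosen for $i$. Its gap is either disjoint from $I_i$, or lies in one of the two parts of $I_i$ that still has entries to receive. In the first case disjointness is clear, and in the second it is Lemma 4(c). Thus (4) applies.

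### 4.4 Failures are local

A *parent* of a piece is a piece of smaller colour that shares a group with it. *Ancestors* are obtained by iterating this relation. A piece has at most $b\ell$ parents, and there are $R$ colours. So a piece and its ancestors together have $O(\ell^{R+1})$ entries.

No group meets two distinct pieces of the same colour. Hence the gaps used by a piece are determined by the points chosen in that piece and in its parents.

Let $E_{\pi,j}$ be the event that $P_j$ overruns but none of its ancestors does. By (4) it has probability at most $k^{-3}$.

This event does not depend on the auxiliary processes. Indeed, take $i\in P_j$. The inequality $T_i<h_i(t_j-x_i^-)$ holds exactly when some point has rescaled score $x+\psi(y)$ below $h_i(t_j-x_i^-)$. Since $\psi\ge0$, any such point lies in the window. So the points of $\Pi$ in the window and band of an entry decide whether its step overruns. If it does not, they also determine the chosen point.

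It follows that $E_{\pi,j}$ is determined by $\Pi$ in the rectangles (window) × (band) of the entries of $P_j$ and its ancestors. These rectangles comprise $O(\ell^{R+2})$ cells, which is at most $M$ for large $k$.

Moreover, $E_{\pi,j}$ is completely specified by a list that gives, for each of these $O(\ell^{R+1})$ entries:

* its position, value and colour;
* the numbers $p_i$ and $q_i$;
* the endpoints of its window and of its band.

All of these are integers of size $O(k)$. So, as $\pi$ ranges over **all** of $S_k$ and $j$ ranges over $[r]$, the number of distinct events $E_{\pi,j}$ is at most
$$\exp\big(O(\ell^{R+1}\log k)\big)\le e^M .$$

### 4.5 Conclusion

By Lemma 3, whp the following holds. For every $\pi\in S_k$ there is $z\in\{0,\dots,L-1\}^2$ such that $\Pi-z$ lies in none of $E_{\pi,1},\dots,E_{\pi,r}$.

For this configuration no piece overruns, since the first piece to do so would trigger its event. The chosen points then form a copy of $\pi$. The windows and the left-to-right passes give the correct horizontal order, and the bands and gaps give the correct vertical order.

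By (3), all these copies lie in one fixed rectangle of area $(\beta+o(1))k^2$. Whp this rectangle contains at most $0.499k^2$ points. Monotonicity in $n$ completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

For a rectangle $B$, let $|B|$ be its area and let $D(B)$ be the length of the longest decreasing chain in $\Pi\cap B$. The *semiperimeter* of $B$ is its width plus its height, and is at least $2\sqrt{|B|}$. A *lattice rectangle* has integer corners and positive area.

### 5.1 Results we use

**(I) Moderate deviations** (Löwe and Merkl [LM]; Löwe, Merkl and Rolles [LMR]; see [BSS, Section 1.2]). There are $C,c>0$ such that, for $|B|\ge1$ and $u\ge0$,
$$\mathbb P\Big(\big|D(B)-2\sqrt{|B|}\big|\ge u|B|^{1/6}\Big)\le Ce^{-cu}.$$
The cited bounds are stronger, and are stated for large $|B|$ and $u$. For bounded $|B|$, use the Poisson tail of the number of points.

**(II) Shift invariance** (Dauvergne [D, Theorem 1.2], following Borodin, Gorin and Wheeler [BGW]). Put i.i.d. geometric weights on $\mathbb Z^2$. The last passage value of a box is the maximum weight of an up-right path between its corners. Call a sequence of boxes *crossing* if their horizontal projections strictly decrease under inclusion and their vertical projections strictly increase. If the boxes of a crossing sequence are translated individually and the new sequence is again crossing, then the joint law of the last passage values is unchanged.

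**(III) Random involutions** (Baik and Rains [BR], including convergence of moments). The longest decreasing subsequence of a uniform fixed-point-free involution of $[2n]$ has mean
$$2\sqrt{2n}+(\mu+o(1))(2n)^{1/6}.$$
Here $\mu=-1.2065\ldots$ is the mean of the GOE Tracy–Widom law (see [Bo] for its value).

**(IV) The BK inequality for Poisson processes** (van den Berg [Be]). For two increasing events depending on a bounded region, the probability that they are witnessed in disjoint regions is at most the product of their probabilities.

### 5.2 Concentric rectangles

For $s$ divisible by 4, define
$$M(s)=\max\big\{D([-u,u]\times[-v,v]):\ u,v\in\mathbb Z_{\ge1},\ u+v=s/2\big\}.$$

**Lemma 5.** *For large $s$, $\ \mathbb EM(s)\le s-\frac12s^{1/3}$.*

*Proof.* By reflection we may count increasing chains instead of decreasing ones.

Statement (II) carries over to increasing chains of $\Pi$ in a fixed finite family of lattice rectangles. To see this, subdivide the plane into squares of side $1/N$. Couple their point counts with i.i.d. geometric variables having the same probability of being zero. With probability tending to 1 as $N\to\infty$, the two arrays agree on the relevant region and no two points there share a row or a column. The last passage values then equal the longest chain lengths.

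Ordered by decreasing $u$, the rectangles $[-u,u]\times[-v,v]$ with $u+v=s/2$ form a crossing sequence. So do their translates $[0,2u]\times[0,2v]$. These translates lie in the triangle $\Delta=\{x,y\ge0,\ x+y\le s\}$. Hence $\mathbb EM(s)$ is at most the expected length of the longest increasing chain in $\Delta$.

Condition on $\Delta$ containing $n$ points. Add their mirror images in the line $x+y=s$, and then apply $y\mapsto s-y$. The result is a uniform fixed-point-free involution of $[2n]$. An increasing chain in $\Delta$, together with its mirror image, becomes a decreasing subsequence of twice the length.

Now $n$ is Poisson with mean $s^2/2$, so $\mathbb E\sqrt{2n}\le s$ and $\mathbb E(2n)^{1/6}\sim s^{1/3}$. By (III), $\mathbb EM(s)\le s+(\mu/2+o(1))s^{1/3}$, and $\mu<-1$. ∎

### 5.3 A moderate number of layers

Write $\rho\oplus\rho'$ for the pattern consisting of $\rho$ with a copy of $\rho'$ above it and to its right. Let $\omega_m$ be the decreasing pattern of length $m$. For a large multiple $m$ of 4, put
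$$g=\lceil(\log m)^4\rceil,\qquad K=2g^3,\qquad\tau=\omega_m^{\oplus K},\qquad S=Km+\tfrac14Km^{1/3}.$$
The notation $\tilde O(\cdot)$ hides a fixed power of $\log m$. In particular it absorbs factors of $g$ and $K$.

**Lemma 6.** *There is $c'>0$ such that, for large $m$, the square $[0,S/2]^2$ contains $\tau$ with probability at most $e^{-c'g}$.*

*Proof.* Put $\lambda=\lfloor m^{3/4}\rfloor$ and $s=m+4\lambda$. For $1\le i\le K$ let $o_i=\frac{(2i-1)m}4(1,1)$. Define $M_i$ like $M(s)$, but with the rectangles centred at $o_i$. Put
$$Z_i=(s-M_i)/m^{1/3}.$$

*Step 1: two likely events.* Lemma 5 gives $\mathbb EZ_i\ge1/2$. There are at most $m$ rectangles in the definition of $M_i$. Each satisfies $2\sqrt{|B|}\le s$ and $|B|^{1/6}\le m^{1/3}$, and the square among them has $2\sqrt{|B|}=s$. So (I) gives
$$\mathbb P(|Z_i|\ge u)=O(me^{-cu}).$$
Truncating $Z_i$ to $[-g,g]$ therefore changes its mean by $o(1)$, and changes its value with probability $e^{-\Omega(g)}$.

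The variable $Z_i$ depends only on the $\ell^1$-ball of radius $s/2$ about $o_i$, and $\|o_{i+2}-o_i\|_1=2m>s$. So the $g^3$ variables with even index are independent, as are the $g^3$ variables with odd index. Apply Hoeffding's inequality to the truncated variables in each class. With probability $1-e^{-\Omega(g)}$ we obtain
$$\sum_{i=1}^KZ_i\ge K/3. \tag{5}$$
By (I) and a union bound over $m^{O(1)}$ rectangles, with probability $1-e^{-\Omega(g)}$ we also have
$$\big|D(B)-2\sqrt{|B|}\big|\le g|B|^{1/6}\quad\text{for every lattice rectangle }B\subseteq[-Km,Km]^2. \tag{6}$$
Assume (5) and (6), and suppose that $[0,S/2]^2$ contains $\tau$. We derive a contradiction.

*Step 2: locating the layers.* Choose points $0=z_0\le z_1\le\dots\le z_K=(S/2,S/2)$, in the coordinatewise order, such that the $i$-th layer lies between $z_{i-1}$ and $z_i$. Let $B_i$ be the lattice rectangle with corners $\lfloor z_{i-1}\rfloor$ and $\lfloor z_i\rfloor+(1,1)$. Denote its width, height and semiperimeter by $w_i$, $h_i$ and $p_i$. Then
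$$\sum_ip_i\le S+2K. \tag{7}$$
Since $D(B_i)\ge m$, (6) gives
$$p_i\ge2\sqrt{w_ih_i}\ge m-gm^{1/3}.$$
Together with (7), this shows that both $p_i$ and $2\sqrt{w_ih_i}$ equal $m+\tilde O(m^{1/3})$. Hence
$$(w_i-h_i)^2=p_i^2-4w_ih_i=\tilde O(m^{4/3}).$$
Summing these estimates over the preceding rectangles shows that the centre of $B_i$ is
$$o_i+(\delta_i,-\delta_i)+\tilde O(m^{1/3}),\qquad\text{where }\delta_i=\tilde O(m^{2/3}).$$

*Step 3: recentring.* The main displacement $(\delta_i,-\delta_i)$ is parallel to the layer, so we can absorb it by extending the layer at both ends. This is the mechanism of slow decorrelation [CFP].

Let $B_i'$ be the rectangle centred at $o_i$ with half-width $u=\lfloor w_i/2\rfloor+\lambda$ and half-height
$$v=s/2-u=h_i/2+\lambda+\tilde O(m^{1/3}).$$
It is one of the rectangles defining $M_i$, and it contains $B_i$. The left and top margins between $B_i$ and $B_i'$ are both $\lambda+\delta_i+\tilde O(m^{1/3})$. The right and bottom margins are both $\lambda-\delta_i+\tilde O(m^{1/3})$.

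Consider the lattice rectangle spanned by the top-left corners of $B_i'$ and $B_i$, and the one spanned by their bottom-right corners. Their semiperimeters add up to $s-p_i$. Each has sides $w,h\sim m^{3/4}$ with $w-h=\tilde O(m^{1/3})$, so $w+h-2\sqrt{wh}=o(1)$. By (6), each contains a decreasing chain whose length is at least its semiperimeter minus $\tilde O(m^{1/4})$.

Joining these two chains to the $i$-th layer gives
$$M_i\ge m+s-p_i-\tilde O(m^{1/4}),$$
that is, $p_i\ge m+Z_im^{1/3}-\tilde O(m^{1/4})$. By (5),
$$\sum_ip_i\ge Km+\tfrac13Km^{1/3}-\tilde O(m^{1/4}).$$
For large $m$ this contradicts (7). ∎

### 5.4 Arbitrarily many layers

For a pattern $\rho$ of length $|\rho|$ and integers $u,v\ge0$, let $Q_\rho(u,v)$ be the probability that $[0,u+1)\times[0,v+1)$ contains $\rho$. For $\theta>0$ put
$$\Phi_\theta(\rho)=\sum_{u,v\ge0}e^{\theta(|\rho|-u-v)}Q_\rho(u,v).$$

Suppose this rectangle contains $\rho\oplus\rho'$. Take a point of the rectangle that separates the two summands, and round it down to $(u',v')$. Then $\rho$ occurs in $[0,u'+1)\times[0,v'+1)$ and $\rho'$ occurs in $[u',u+1)\times[v',v+1)$, with witnesses in disjoint regions. By (IV), $Q_{\rho\oplus\rho'}$ is at most the convolution of $Q_\rho$ and $Q_{\rho'}$. Therefore
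$$\Phi_\theta(\rho\oplus\rho')\le\Phi_\theta(\rho)\,\Phi_\theta(\rho'). \tag{8}$$

**Lemma 7.** *For every sufficiently large multiple $m$ of 4, there is $\theta>0$ with $\Phi_\theta(\tau)\le1/e$.*

*Proof.* Let $\theta_0=cm^{-1/3}$, with $c$ as in (I). By (I), each term of $\Phi_{\theta_0}(\omega_m)$ with $u+v+2\le m$ is $O(1)$. Using $Q\le1$, the other terms sum to $O(m^{4/3})$. So $\Phi_{\theta_0}(\omega_m)\le m^3$ for large $m$, and (8) gives $\Phi_{\theta_0}(\tau)\le m^{3K}$.

Put $\eta=(\log m)^2/K\le1/2$ and $\theta=\eta\theta_0$. We split the sum $\Phi_\theta(\tau)$ into two parts.

If $u+v+2\le S$, the rectangle has area at most $S^2/4$, so $Q_\tau(u,v)\le e^{-c'g}$ by Lemma 6. The corresponding term equals
$$\Big(e^{\theta_0(Km-u-v)}Q_\tau(u,v)\Big)^{\eta}\,Q_\tau(u,v)^{1-\eta}\le m^{3K\eta}e^{-c'g/2}=e^{3(\log m)^3-c'g/2}.$$
There are $m^{O(1)}$ such terms, so their sum tends to 0.

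The remaining terms sum to at most
$$\sum_{j>S-2}(j+1)e^{-\theta(j-Km)}\le m^{O(1)}e^{-\theta Km^{1/3}/4}=m^{O(1)}e^{-c(\log m)^2/4},$$
which also tends to 0. ∎

*Proof of Theorem 2.* Fix $m$ and $\theta$ as in Lemma 7. Put $N=Km$ and $\delta=1/(2\theta N)$. Given $k$, let $r=\lfloor k/N\rfloor$ and $u=\lfloor(1+\delta)k/2\rfloor$.

The pattern $\pi_{k,m}$ contains $\tau^{\oplus r}$, and $\Phi_\theta(\tau^{\oplus r})\le e^{-r}$ by (8). Keeping only the term $(u,u)$ of this sum gives
$$Q_{\pi_{k,m}}(u,u)\le e^{\theta(2u-rN)-r}\le e^{-k/(2N)+O(1)}.$$
The square $[0,u+1)^2$ has area at least $(1+\delta)^2k^2/4$. So for large $k$, with probability at least $1/2$, it contains at least $(1/4+\delta/2)k^2$ points. By monotonicity, every $n\le(1/4+\delta/2)k^2$ satisfies
$$\mathbb P(\sigma_n\text{ contains }\pi_{k,m})\le2Q_{\pi_{k,m}}(u,u).$$
The theorem follows with $\varepsilon=\delta/2$ and $c_0=1/(3N)$. ∎
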